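# Simplicial arrangements of rank at least four are classical, with finitely many exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, apart from the arrangements of type $A$ and those between types $D$ and $B$, there are only finitely many combinatorial types of irreducible real simplicial hyperplane arrangements of rank at least four. There are no exceptions in rank at least $111$. In particular, in large rank every irreducible simplicial arrangement is crystallographic and comes from a Weyl groupoid.

## 1. Introduction

An *arrangement of rank $r$* is a finite set of linear hyperplanes, with zero intersection, in a real vector space $V$ of dimension $r$. It is *simplicial* if every chamber is a simplicial cone, and *irreducible* if it is not a product. For $r\ge3$, the following linear forms define irreducible simplicial arrangements:

- $A_r$: the forms $x_i-x_j$, $0\le i<j\le r$, on $\mathbb R^{r+1}/\mathbb R(1,\dots,1)$.
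- $D_r^S$, for $S\subseteq\{1,\dots,r\}$: the forms $x_i\pm x_j$, $1\le i<j\le r$, and $x_i$, $i\in S$.

We call an arrangement *classical* if it is linearly isomorphic to one of these. There are $r+2$ classical arrangements in each rank $r\geq 4$, and $A_3\cong D_3^\emptyset$.

### Previous results

The classification of simplicial arrangements is a long-standing problem. In rank three, Grünbaum [Gr] conjectured that there are three infinite families and only finitely many further examples. The classification is known up to $27$ hyperplanes (Cuntz [C2]), and asymptotically under a linear bound on the number of double points (Panov–Tahar [PT]). Silva [Si] recently found a sporadic example with $51$ hyperplanes. In rank four there is a catalogue of examples due to Grünbaum and Shephard [GS]; see also [JP].

To our knowledge, all previous classification or finiteness theorems in rank at least four need an additional hypothesis.

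- Cuntz [C1] showed that the *crystallographic* simplicial arrangements, defined by an integrality axiom, correspond to finite Weyl groupoids. Cuntz and Heckenberger [CH] classified these: in rank at least three, the irreducible ones are classical apart from $74$ examples of rank at most eight. A computer-free proof of finiteness in each rank is in [C3].
- Cuntz and Mücksch [CM] classified the *supersolvable* simplicial arrangements.
- Geis [Ge] proved finiteness for *simply laced* simplicial arrangements of rank four whose characteristic polynomial has only real roots.

### New results

We assume only simpliciality and irreducibility.

**Theorem A.** *For every $r\ge4$ there is a number $n_r$ such that every irreducible simplicial arrangement of rank $r$ has at most $n_r$ hyperplanes.*

**Theorem B.** *Every irreducible simplicial arrangement of rank at least $111$ is classical.*

Together they give the analogue of Grünbaum's finiteness conjecture in all higher ranks at once.

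**Main Theorem.** *Up to combinatorial isomorphism, there are only finitely many non-classical irreducible simplicial arrangements of rank at least four.*

The classical arrangements are crystallographic: for $D_r^S$, take the roots $\pm x_i\pm x_j$ and $\pm2x_i$, $i\in S$. So for irreducible arrangements of large rank, the integrality axiom of [C1] can always be satisfied.

The theorems also apply to the arrangements of simple zonotopes, of Euclidean $\vee$-systems [BPV], and of inscribed zonotopes [MS], since all of these are simplicial. For example, Manecke and Sanyal [MS] conjecture that strongly inscribable arrangements are restrictions of reflection arrangements. Since $D_r^S$ is a restriction of $D^\emptyset_{r+|S|}$, Theorem B proves this, up to linear isomorphism, for irreducible arrangements of rank at least $111$.

We do not list the exceptions or compute $n_r$, and we do not settle rank three. The number $111$ is presumably not optimal. The arrangement $E_8$ shows that it cannot be lowered below $9$.

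### Methods

The proofs of Theorems A and B are independent.

For Theorem A (Section 3), we show that a large simplicial arrangement of rank four contains so many complete quadrilaterals that its normal vectors have additive structure. Simpliciality also forces many normal vectors into convex position, and the two properties are incompatible.

For Theorem B (Sections 4 and 5), we average a weighted edge count of the Coxeter diagrams of the chambers. This gives an invariant with values in $[0,1)$. A non-classical arrangement of rank $r\ge 6$ has a non-classical restriction on which the invariant is larger by at least $1/(3r)$. The divergence of the harmonic series then bounds $r$.

## 2. Preliminaries

### Roots and diagrams

A *root* is any linear form defining a hyperplane of the arrangement. We identify the arrangement with the set $P\subset\mathbb P(V^*)$ of its roots up to scalars, called *points*.

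A *flat* is the set of points of $P$ in a subspace spanned by roots. *Lines* and *planes* are flats of rank $2$ and $3$. A line is *long* if it has at least three points. For $e\in P$, the restriction $P/e$ is the image of $P\setminus\{e\}$ in $\mathbb P(V^*/e)$. A plane is reducible exactly when it consists of a line and one further point.

From now on $P$ is simplicial. A chamber $K$ has *simple roots* $\alpha_1,\dots,\alpha_r$, which are positive on $K$ and define its walls. For $J\subseteq\{1,\dots,r\}$, let $F_J$ be the flat spanned by the $\alpha_j$, $j\in J$, and put $m_{ij}=|F_{\{i,j\}}|$. The *diagram* of $K$, which is the Coxeter graph of [CM], has nodes $1,\dots,r$ and an edge $ij$ with label $m_{ij}$ whenever $m_{ij}\ge3$. A *triple* is a set of three nodes.

We use the following standard facts.

**(F1)** Flats and restrictions of $P$ are simplicial. Every flat is an $F_J$ for some chamber $K$, and the $\alpha_j$, $j\in J$, are the simple roots of a chamber of $F_J$. The facet $K/i$ of $K$ in $\ker\alpha_i$ is a chamber of $P/\alpha_i$, whose simple roots are the images of the other $\alpha_j$.

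**(F2)** *Crossing node $i$* gives the adjacent chamber $s_iK$. Its simple roots are $-\alpha_i$ and $\alpha_j+c_j\alpha_i$ for $j\ne i$, where $c_j\ge0$ is maximal such that this form is a root. Thus $c_j=0$ exactly when $m_{ij}=2$. We carry the names of the nodes along. If $m_{ij}=2$, then $s_is_jK=s_js_iK$.

**(F3)** The chambers reached from $K$ by crossing nodes in $J$ form the *$J$-residue* of $K$. They correspond bijectively to the chambers of $F_J$.

The next lemma is essentially known; compare [CM].

**Lemma 2.1.**

(a) *Crossing $i$ preserves the labels $m_{ij}$. It can change whether $j$ and $l$ are adjacent only if both are neighbours of $i$.*

(b) *For any chamber $K$, the arrangement $P$ is irreducible if and only if the diagram of $K$ is connected.*

(c) *If $P$ is irreducible, so is every $P/e$.*

*Proof.* A reducible arrangement has disconnected diagrams. Conversely, suppose that $r=3$ and $m_{12}=m_{13}=2$. The closures of $K$ and $s_1K$ together contain the subspace $\alpha_2=\alpha_3=0$. A root other than $\alpha_1$ has the same sign on both chambers, so it vanishes on this subspace. Hence $P=\{\alpha_1\}\cup F_{\{2,3\}}$.

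So, in any rank, crossing a node of a disconnected triple preserves the labels of that triple, and crossing a node of a connected triple keeps it connected. This gives (a).

By (a) and (F2), a splitting of one diagram into two parts with no edges between them persists in all chambers, with the same two spans. Every root is, up to sign, simple for some chamber. This gives (b).

An irreducible plane $F$ has $|F/e|\ge3$ for each $e\in F$. Otherwise $F$ would be a union of two long lines through $e$, and would have a parallelogram as a chamber in the chart $e=1$. Therefore any two neighbours of $i$ become adjacent in $K/i$. Edges not containing $i$ persist. So the diagram of $K/i$ is connected, which gives (c). ∎

### Rank three

In rank three we draw the hyperplanes in the projective plane $\mathbb P(V)$ or on the sphere. A line of $P$ with $m$ points then corresponds to a *vertex* of multiplicity $m$, which is *double* if $m=2$. If $P$ is irreducible, Lemma 2.1(b) says:

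$$\text{no edge joins two double vertices.}\tag{1}$$

Let $N$ be the number of chambers in $V$. A projective vertex of multiplicity $m$ lies on $4m$ of them. By Euler's formula there are $N/4+1$ projective vertices.

A *complete quadrilateral* consists of six distinct points $a,b,c,f,g,h$, where $a,b,c$ are not collinear, and the points $f\in ab$, $g\in bc$, $h\in ac$ are collinear. Each of the six points can play the role of $a$.

**Lemma 2.2.** *Let $P$ be irreducible and simplicial of rank three.*

(a) *If a line $L$ has $m$ points, then $P\setminus L$ contains $m$ points of which no three are collinear. In particular $m\le|P|/2$.*

(b) *Every point of $P$ belongs to a complete quadrilateral in $P$. In particular $|P|\ge 6$, and every point lies on at least two long lines.*

*Proof.* (a) Let $v$ be a vertex on the sphere corresponding to $L$. The union $Q$ of the $2m$ closed chambers at $v$ is convex, because it is a closed chamber of the hyperplanes not through $v$. Each of the $2m$ neighbours of $v$ is a corner of $Q$ unless it is double. By (1), $Q$ has at least $m$ corners, and it has four if $m=2$. So $Q$ is a convex polygon with at least $m$ sides. No three hyperplanes defining its sides are concurrent.

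(b) If $v$ is double, the four sides and two diagonals of $Q$ give a complete quadrilateral in $P$. So it suffices to show that each hyperplane $H$ is a wall of a chamber with a double vertex. We use the nearest-vertex argument familiar from the Sylvester–Gallai theorem; compare [KM].

In an affine chart containing all vertices, let $v\notin H$ be a vertex nearest to $H$. The hyperplanes through $v$ meet $H$ in points $p_1<\dots<p_m$. If $m=2$, the triangle $vp_1p_2$ is a chamber, since a hyperplane cutting it would create a nearer vertex. If $m\ge3$, then $p_2$ is double, since a third hyperplane through $p_2$ would cross $vp_1$ or $vp_3$ at a nearer vertex. ∎

**Lemma 2.3.** *Let $P$ be irreducible and simplicial of rank three, with $n$ points and $N$ chambers. One of the following holds.*

(a) *$P$ is classical and $N=8(n-3)$.*

(b) *$n=10$, $N=60$, and at least $12$ chambers have no double vertex.*

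(c) *$P$ is not classical and $N\ge9(n-3)$.*

*Proof.* For $n\le12$ we use Grünbaum's catalogue [Gr], which is complete in this range [C2].

- For each $n=6,7,8,9$ there is one combinatorial type, that of $D_3^S$, and $N=8(n-3)$.
- For $n=10$ we have $N=60$ and at most six double vertices.
- For $n=11$ and $n=12$ we have $N=72$ and $N=84$, respectively.

The type $D_3^S$ has a unique realization up to linear isomorphism. Indeed, $D_3^\emptyset$ is a complete quadrilateral, and $x_i$ is the intersection of the lines spanned by $x_i\pm x_j$ and by $x_i\pm x_l$.

Now let $n\ge13$, and let $m$ be the largest multiplicity. Suppose $m\geq5$. Start with $m$ concurrent hyperplanes and add the others one at a time. Each adds at least $2m$ chambers. Since $m\le n/2$,
$$N\ge2m(n-m+1)\ge10(n-4)\ge9(n-3).$$

Suppose $m\le4$, and let $t_j$ count the vertices of multiplicity $j$. Euler's formula and $3N=\sum 4jt_j$ give $t_2=3+t_4$ and $N=8+4t_3+8t_4$. Also $\binom n2=3+3t_3+7t_4$. Hence
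$$N\ge8+\tfrac87\left(\tbinom n2-3\right)\ge9(n-3).\qquad∎$$

## 3. Proof of Theorem A

It suffices to treat rank four. Indeed, suppose that $r\ge5$ and that $n_{r-1}$ exists. Every line embeds in some restriction, so it has at most $n_{r-1}$ points. At most $n_{r-1}$ lines pass through a given point. Thus $|P|\le n_{r-1}^2$.

Suppose, then, that $P$ runs through a sequence of irreducible simplicial arrangements of rank four with $n=|P|\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. A set is *large* if its size is $\gg n$. We write $[x]$ for the projective point of a nonzero vector $x\in V^*=\mathbb R^4$.

We use the following theorems. See [TV] for the last three.

- **Szemerédi–Trotter [ST].** For $k\geq2$, the number of real lines containing at least $k$ of $n$ given points is $O(n^2/k^3+n/k)$.
- **Beck [Be].** A set of $n$ points in real space, at most half of which are collinear, spans $\gg n^2$ lines.
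- **Elekes [El]; see also [Mu].** Let $A\subset\mathbb R$ with $|A|\le n$. If $\gg n$ lines of finite nonzero slope each contain $\gg n$ points of $A\times A$, then $\gg n$ of them are parallel or $\gg n$ of them are concurrent. (The formulation with exactly $|A|$ lines implies this one, by passing to a random subset of $A$.)
- **Balog–Szemerédi–Gowers.** If $|T|\le n$ and $t_1-t_2=t_3-t_4$ has $\gg n^3$ solutions in $T$, then $T$ has a large subset $T'$ with $|T'+T'|\ll n$.
- **Freiman.** If $Z\subset\mathbb R^4$ and $|Z+Z|\ll|Z|$, then $Z$ lies in a set $\{\sum_{i=1}^dk_ib_i: k_i\in\mathbb Z,\ |k_i|\le N_i\}$ with $b_i\neq0$, $d=O(1)$ and $\prod(2N_i+1)\ll|Z|$. By Roth's theorem, such a set $Z$ contains a nontrivial three-term arithmetic progression once $|Z|$ is large enough.
- **Plünnecke.** If $|Z+Z'|\le\kappa|Z'|$, then $|Z+Z|\le\kappa^2|Z'|$.

### Additive structure

**Proposition 3.1.** *Let $X\subseteq P$ be large, and suppose that every line contains $o(n)$ points of $X$. Then there are vectors $u,v,w$ and a large set $T\subset V^*$ with $|T+T|\ll n$ such that:*

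(a) *for each $t\in T$, the vectors $u+t,v+t,w+t$ are roots spanning a plane with $O(1)$ points, and $[u+t]\in X$;*

(b) *each of the maps $t\mapsto[u+t]$, $t\mapsto[v+t]$, $t\mapsto[w+t]$ is injective on $T$.*

*Proof.* **Step 1: many small irreducible planes.** By Beck's theorem, $\gg n$ points $x\in X$ satisfy $|P/x|\gg n$. Fix such a point. By Lemmas 2.1(c) and 2.2(a) and Beck's theorem, $P/x$ has $\gg n^2$ vertices, and hence $\gg n^2$ chambers.

Each node of a connected diagram on four nodes belongs to a connected triple. So each chamber of $P/x$ has a vertex corresponding to a line $\Pi/x$, where $\Pi$ is an irreducible plane of $P$ through $x$.

By Szemerédi–Trotter and dyadic summation, the vertices of multiplicity greater than $M$ lie on $O(n^2/M^2+n\log n)$ chambers in total. Taking $M$ to be a sufficiently large constant, we obtain $\gg n^2$ irreducible planes $\Pi\ni x$ with $|\Pi/x|\le M$.

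Such a plane is covered by $M$ lines. Any subset with no three collinear points therefore has size at most $2M$. By Lemma 2.2(a), each line of $\Pi$ has at most $2M$ points. Thus $|\Pi|\le C:=2M^2$.

By Lemma 2.2(b), there are $\gg n^3$ non-collinear triples $(a,b,c)\in X\times P\times P$ that span a plane with at most $C$ points and extend to a complete quadrilateral $a,b,c,f,g,h$.

**Step 2: choosing vectors.** For each ordered pair of points on a long line with at most $C$ points, choose a third point of that line at random. Do this three times independently, obtaining functions $f,g,h$. For some outcome, there is a set $\mathcal T_0$ of $\gg n^3$ of the above triples for which $f(a,b)$, $g(b,c)$, $h(a,c)$ are collinear.

Suppose that a triple in $\mathcal T_0$ is represented by vectors $a,b,c$. Then any two of the equations
$$[a-b]=f(a,b),\qquad[b-c]=g(b,c),\qquad[a-c]=h(a,c)\tag{2}$$
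imply the third, because $a-c=(a-b)+(b-c)$.

By two applications of Cauchy–Schwarz, there are points $a_0,c_0$ and $\gg n^3$ triples $(a,b,c)$ for which
$$(a,b,c_0),\quad(a_0,b,c_0),\quad(a_0,b,c),\quad(a,b,c)$$
all lie in $\mathcal T_0$. Fix a vector for $c_0$. Choose the other vectors, separately for each of the three positions, as follows:

- scale each $a$, and also $a_0$, so that $[a-c_0]=h(a,c_0)$;
- scale each $b$ so that $[b-c_0]=g(b,c_0)$;
- scale each $c$ so that $[a_0-c]=h(a_0,c)$.

Going through the four displayed triples in order, we find that each satisfies two, and hence all three, of the equations (2).

We now have sets of roots $R_1,R_2,R_3$, each containing at most one vector per point, with $[R_1]\subseteq X$. We also have a set $\mathcal T\subseteq R_1\times R_2\times R_3$ of $\gg n^3$ linearly independent triples. Each spans a plane with at most $C$ points, and its three differences are roots.

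**Step 3: many homotheties.** On $\mathcal T$, the triple of directions $([a-b],[b-c],[a-c])$ takes at most $Cn^2$ values. So $\gg n^4$ ordered pairs of elements of $\mathcal T$ have the same directions. Two triangles with parallel corresponding sides are related by a unique map $\varphi(x)=sx+t$ with $s\in\mathbb R\setminus\{0\}$ and $t\in V^*$. Put $\mathcal T_\varphi=\{\tau\in\mathcal T:\varphi(\tau)\in\mathcal T\}$. Then
$$\sum_\varphi|\mathcal T_\varphi|\gg n^4.$$

The sizes of the projections of the sets $\mathcal T_\varphi$ to $R_1\times R_2$ sum to at most $Cn^3$. Indeed, $a,b,\varphi(a),\varphi(b)$ determine $\varphi$. Given the first three, $[\varphi(b)]$ lies on the line through $[\varphi(a)]$ and $[a-b]$, which has at most $C$ points. The same bound holds for the other two projections.

By the Loomis–Whitney inequality, $|\mathcal T_\varphi|^2$ is at most the product of the sizes of its three projections. Hence
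$$\sum_\varphi|\mathcal T_\varphi|^{2/3}\le Cn^3.$$
The maps with $|\mathcal T_\varphi|\le\varepsilon n^3$ therefore contribute at most $C\varepsilon^{1/3}n^4$ to $\sum|\mathcal T_\varphi|$. Since always $|\mathcal T_\varphi|\le n^3$, there is a large set $\mathcal H$ of maps with $|\mathcal T_\varphi|\gg n^3$. Each of them sends $\gg n$ elements of $R_1$ into $R_1$.

**Step 4: many of them have the same ratio.** Choose a generic linear functional $\ell$ on $V^*$. It is injective on $R_1$. The map $(s,t)\mapsto(s,\ell(t))$ is injective on $\mathcal H$, and it preserves non-collinearity of any three elements of $\mathcal H$ with distinct values of $s$. Apply Elekes's theorem to $\ell(R_1)$ and the lines $y=sx+\ell(t)$.

Suppose that $\gg n$ of these lines are concurrent. The corresponding pairs $(s,t)$ are then collinear with distinct values of $s$. So these maps have the form $\varphi(x)=q+s(x-p)$ with $p,q$ fixed. Some $a\in R_1\setminus\{p\}$ is sent into $R_1$ by $\gg n$ of them. Its images give $\gg n$ collinear points of $X$, contrary to the hypothesis.

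So $\gg n$ maps in $\mathcal H$ have the same ratio $s$. Some triple $(a,b,c)$ belongs to $\mathcal T_\varphi$ for $\gg n$ of these maps. Let $T_1$ be the set of their translation parts, and put $(u,v,w)=(sa,sb,sc)$. Then (a) and (b) hold on $T_1$, and $|T_1|\le n$.

There are $\gg n^2$ pairs $(a',t)\in R_1\times T_1$ with $sa'+t\in R_1$. By Cauchy–Schwarz, $s(a'-a'')=t_1-t_2$ has $\gg n^3$ solutions with $a',a''\in R_1$ and $t_1,t_2\in T_1$. By Cauchy–Schwarz again, $t_1-t_2=t_3-t_4$ has $\gg n^3$ solutions in $T_1$. The Balog–Szemerédi–Gowers theorem gives $T\subseteq T_1$. ∎

**Corollary 3.2.** *Every line of $P$ has $o(n)$ points.*

*Proof.* By (F1) and Lemma 2.1(b), every long line lies in an irreducible plane. If some line were large, Lemma 2.2(a) would give a large set $X$ with no three collinear points. The set $T$ of Proposition 3.1 contains a three-term progression. This gives three distinct collinear points $[u+t]$ of $X$, a contradiction. ∎

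Thus Proposition 3.1 applies to every large subset of $P$.

### Two incompatible estimates

Let $\Lambda\subset V^*$ be a two-dimensional subspace. A *page* is the preimage of an open ray in $V^*/\Lambda\cong\mathbb R^2$. Divide the rays into four half-open quadrants.

Suppose that $Z_1,\dots,Z_q\subseteq Z$ lie in distinct pages of one quadrant, listed in angular order. The sets $Z_i+Z_{i+1}$ project into disjoint open sectors. Therefore
$$\sum_{i<q}|Z_i+Z_{i+1}|\le|Z+Z|.\tag{3}$$
This device is due to Solymosi [So].

For a line $L$ of $P$, let $I(L)$ be the number of irreducible planes containing $L$.

**Proposition 3.3.** *One can choose a line $L$ of $P$ with $|L|\to\infty$ and $|L|\,I(L)\gg n$.*

*Proof.* Apply Proposition 3.1 to $X=P$, and put
$$Y=(u+T)\cup(v+T)\cup(w+T).$$
This is a large set of roots, with at most three vectors per point, and $|Y+Y|\ll n$. Let $G\supseteq Y$ be given by Freiman's theorem, and put $D=G+G$. Then $Y-Y\subseteq D$, and both $|D|$ and $|Y+D|$ are $O(n)$.

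For a subspace $U$, put $g(U)=|D\cap U|$. Every coset of $U$ that meets $Y$ contains at least $g(U)$ elements of $Y+D$. Hence
$$Y\text{ meets }O(n/g(U))\text{ cosets of }U.\tag{4}$$

*Choice of the line.* Let $b$ be a generator of $G$ with largest $N_i$. Then $g(\mathbb Rb)\to\infty$. Consider the two-dimensional subspaces $\Lambda\ni b$ that meet $Y\setminus\mathbb Rb$. By (4), there are $O(n/g(\mathbb Rb))$ of them. They are disjoint outside $\mathbb Rb$, so $\sum_\Lambda g(\Lambda)\ll n$.

Consequently, for a small constant $\varepsilon>0$, those with
$$|Y\cap\Lambda|\ge\varepsilon g(\Lambda)\tag{5}$$
cover at least half of $Y$. By Corollary 3.2, their number tends to infinity.

Call a three-dimensional subspace *heavy* if it contains at least $|Y|/1000$ elements of $Y$. Two heavy subspaces share $o(n)$ elements of $Y$, so there are $O(1)$ heavy subspaces. Choose $\Lambda$ satisfying (5) that is not the intersection of two of them. Let $L$ be the corresponding line of $P$, and put $g=g(\Lambda)$. Then $g\to\infty$ and $|L|\gg g$.

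*Counting planes.* Obtain $Y_0$ from $Y$ by removing the vectors in $\Lambda$ and those in the heavy subspace containing $\Lambda$, if there is one. By Proposition 3.1(a), a heavy subspace omits at least one of $u+t,v+t,w+t$ for each $t\in T$. It therefore omits at least $|T|/3\ge|Y|/9$ elements of $Y$. So in either case $|Y_0|\ge|Y|/9$ for large $n$. Each page contains fewer than $|Y|/1000$ elements of $Y_0$.

Fix a constant $M$ and a quadrant. Let $Z_1,\dots,Z_q$ be those intersections of $Y_0$ with pages of this quadrant that have more than $Mg$ elements, in angular order. If $z+z'=y+y'$ with $z,y\in Z_i$ and $z',y'\in Z_{i+1}$, then $z-y\in D\cap\Lambda$. Thus
$$|Z_i+Z_{i+1}|\ge|Z_i||Z_{i+1}|/g\ge M|Z_i|.$$
By (3), such pages in all four quadrants contain at most $4(|Y+Y|/M+|Y|/1000)$ elements of $Y_0$. For sufficiently large $M$, this is less than $|Y|/18$. So $\gg n$ elements of $Y_0$ lie in pages containing at most $Mg$ of them.

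A reducible plane through the long line $L$ has only one point outside $L$. By (4), the reducible planes through $L$ account for only $O(n/g)=o(n)$ elements of $Y_0$. Each plane through $L$ gives two pages. Hence $I(L)\gg n/g\gg n/|L|$. ∎

**Proposition 3.4.** *If $L$ is a line of $P$ and $|L|\to\infty$, then $|L|\,I(L)=o(n)$.*

*Proof.* Put $m=|L|$, and suppose that $mI(L)\gg n$. In each irreducible plane through $L$, use Lemma 2.2(a) to choose exactly $m$ points outside $L$, no three collinear. Their union $X$ has size $mI(L)\le n$ and is large.

By Proposition 3.1, there is a large set $Z$ of vectors representing distinct points of $X$, with $|Z+Z|\ll n$. Consider the pages for the span of $L$. The set $Z$ meets at most $2n/m$ pages, each in at most $m$ vectors. So some quadrant has $\gg n/m$ pages that each contain $\gg m$ vectors of $Z$.

By Corollary 3.2, $n/m\to\infty$. Applying (3) to these pages, we find two of them whose intersections $Z_i,Z_{i+1}$ with $Z$ satisfy $|Z_i+Z_{i+1}|\ll m$. Plünnecke's inequality gives $|Z_i+Z_i|\ll|Z_i|$. Since $|Z_i|\to\infty$, the set $Z_i$ contains a three-term progression. This yields three collinear points among those chosen in one plane, a contradiction. ∎

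Propositions 3.3 and 3.4 contradict each other. This proves Theorem A. ∎

## 4. Recognizing classical arrangements

### Lifting from a restriction

**Lemma 4.1.** *Let $F$ be a simplicial arrangement of rank three with coordinates $x,y,z$.*

(a) *Suppose $F$ consists of $z\pm x$, $z\pm y$, possibly $z$, and at least two roots in $\langle x,y\rangle$. Then the latter are $x+y$, $x-y$ and a subset of $\{x,y\}$.*

(b) *Suppose $F$ consists of $z$, $x-y$, the roots $x-sz$ for $s\in E$, and the roots $y-sz$ for $s\in E'$, where $|E|,|E'|\ge2$. Then $E=E'$ and $|E|=2$.*

(c) *Suppose $F$ consists of the roots listed in (b), with $|E|,|E'|\ge2$, and also $x+y$. Then for some $\rho>0$, each of $E,E'$ is $\{\pm\rho\}$ or $\{0,\pm\rho\}$.*

*Proof.* In each case $F$ is irreducible. We apply (1) in the chart $z=1$.

(a) Vertices in the interior of a side of the square $[-1,1]^2$ are double. If a corner were double, the two sides at that corner would have no interior vertices. Then at most one hyperplane would pass through the origin. So both diagonals are present. Any further hyperplane through the origin, other than an axis, would meet one of $x=\pm1$ and one of $y=\pm1$ in adjacent double vertices.

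(b) The diagonal $x=y$ has a double vertex at infinity. So its last finite vertex in each direction is not double. Thus $E$ and $E'$ have the same maximum $M$ and the same minimum $\mu$. The vertex $(M,\mu)$ is double. A third element of $E$ or $E'$ would give it a double neighbour.

(c) Let $\rho$ be the largest absolute value in $E\cup E'$. Both diagonals have double vertices at infinity. So if one side of the square $[-\rho,\rho]^2$ lies on a hyperplane, its endpoints are not double, and the adjacent sides lie on hyperplanes too. Hence $\pm\rho\in E\cap E'$.

Suppose that there is a next largest absolute value $\rho'>0$, say with $x=\rho'$ a hyperplane. The vertices $(\rho',\pm\rho)$ are double, so their neighbours $(\rho',\pm\rho')$ are not. Repeating this argument gives $\pm\rho'\in E\cap E'$. The segment from $(-\rho',\rho)$ to $(\rho',\rho)$ then has at least two vertices, all double, contradicting (1). ∎

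**Proposition 4.2.** *Let $P$ be irreducible and simplicial. If some restriction $P/e$ is classical of rank $q\ge4$, then $P$ is classical.*

*Proof.* Call a point of $P/e$ *multiple* if it has at least two lifts to $P$. Multiple points exist, because $e$ lies on a long line. We make three observations.

1. *Two multiple points span a long line.* The plane above their line contains two long lines, so it is irreducible. Apply Lemma 2.1(c).
2. *A long line with a multiple point has at least two.* The plane above it has a long line and at least two further points, so it is irreducible. Apply Lemma 2.2(b) to $e$.
3. *The lifts of a long line without multiple points are collinear.* By Lemma 2.2(b), the plane above it is reducible. As its restriction is long, that plane consists of $e$ and a line not through $e$.

Let $F\subseteq P/e$ be a classical subarrangement without multiple points, whose long lines are lines of $P/e$. By (F2), all its roots are obtained from a simple system by repeatedly taking points on long lines spanned by earlier roots. By observation 3, its lifts lie in a complement of $\langle e\rangle$. Identifying this complement with $V^*/e$, we may assume that *the roots of $F$ lift to themselves*.

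Number the coordinates of $P/e$ as $x_0,x_1,\dots$.

**Case 1: some root involving two coordinates is multiple.** After a change of coordinates, observation 2 lets us assume that $x_0-x_1$ and $x_0-x_2$ are multiple. Let $\mathcal Y=\{x_j:j\ge1\}$ in type $A$, and $\mathcal Y=\{\pm x_j:j\ge1\}$ in type $D_q^S$.

If $y\in\mathcal Y$ has index at least $3$, then $x_1-y$ is not multiple, by observation 1 applied with $x_0-x_2$. So $x_0-y$ is multiple, by observation 2. In type $D_q^S$, for $j=1,2$, the root $x_j+x_3$ is likewise not multiple. The line $\{x_0-x_3,\ x_j+x_3,\ x_0+x_j\}$ then shows that $x_0+x_j$ is multiple.

Thus all $x_0-y$ with $y\in\mathcal Y$ are multiple. By observation 1, no root that does not involve $x_0$ is multiple. We may assume that those roots lift to themselves.

Apply Lemma 4.1(b) to the planes above the lines $\{x_0-y,\ x_0-y',\ y-y'\}$, where $y,y'$ have different indices. We obtain two numbers $s\ne s'$, independent of $y$, such that the lifts of $x_0-y$ are exactly $x-y$ and $x'-y$, where $x=x_0-se$ and $x'=x_0-s'e$. The root $e$ is proportional to $x-x'$.

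In type $A$, this shows that $P\cong A_{q+1}$. In type $D_q^S$, observation 1 applied to $x_0\pm x_1$ shows that $x_0$ is a root of $P/e$. The remaining roots of $P$ are $e$ and the lifts of $x_0$, and all lie in $\langle x,x'\rangle$. Lemma 4.1(a), applied in $\langle x,x',x_1\rangle$, shows that they are $x\pm x'$ and a subset of $\{x,x'\}$. So $P$ is classical.

**Case 2: only coordinate roots are multiple.** By observation 2, every $x_i$ is then a multiple root. We may assume that all $x_i\pm x_j$ lift to themselves. By Lemma 4.1(c), there is one $\rho>0$ such that the lifts of each $x_i$ are $x_i\pm\rho e$ and possibly $x_i$. So $P$ is classical, with $\rho e$ as the additional coordinate. ∎

### Recognition from one chamber

We say that a triple $T$ is classical, or of type $A_3$, if the flat $F_T$ is.

**Lemma 4.3.** *Suppose that the diagram of $K$ is the path $1,\dots,r$ with all labels $3$. Assume that either*

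(a) *$r=3$ and the diagram of $s_2K$ is a path, or*

(b) *$r\ge4$ and all connected triples of $K$ are of type $A_3$.*

*Then $P\cong A_r$. If the simple roots are scaled so that all $\alpha_i+\alpha_{i+1}$ are roots, then the roots are the sums of consecutive simple roots.*

*Proof.* Use this scaling and put $p=r-1$. Write the simple roots as
$$x_1,\quad x_2-x_1,\quad\dots,\quad x_p-x_{p-1},\quad z-x_p.$$
By hypothesis or by induction, the flats $F_{\{1,\dots,r-1\}}$ and $F_{\{2,\dots,r\}}$ consist of the $x_i-x_j$ together with the $x_i$ and the $z-x_i$, respectively. The $\{2,\dots,r-1\}$-residue of $K$ therefore consists of the chambers
$$0<x_{\sigma(1)}<\dots<x_{\sigma(p)}<z,$$
one for each permutation $\sigma$.

In each of them the two end nodes are non-adjacent. This is the hypothesis in case (a), and follows from Lemma 2.1(a) in case (b). So all their diagrams are paths with labels $3$.

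Let $e_i\in V$ have $x_i=1$ and all other coordinates, including $z$, equal to zero. By (F2), crossing the first node gives a chamber whose closure contains $-e_{\sigma(1)}$. Crossing the last node gives one whose closure contains $e_{\sigma(p)}$.

A root other than the $x_i$, $z-x_i$, $x_i-x_j$ has the same sign on all these chambers. It therefore vanishes at every $e_i$, and so is proportional to $z$. Finally, $z$ is a root, since the irreducible plane $\langle x_1,x_2,z\rangle$ has at least six points. ∎

We recall the chambers of $D_q^S$, in coordinates $y_1,\dots,y_q$. Call the forms $\pm y_j$ *signed coordinates*. A generic point gives a decreasing sequence $y^{(1)}>\dots>y^{(q)}>0$ of signed coordinates. The simple roots of its chamber are the consecutive differences and one more root. That root is $y^{(q)}$ if its index is in $S$, and $y^{(q-1)}+y^{(q)}$ otherwise.

**Lemma 4.4.** *Let $K$ have nodes $0,1,\dots,q$. Suppose that $F=F_{\{1,\dots,q\}}$ is $D_q^S$ in coordinates $y_1,\dots,y_q$, and that $K$ induces the chamber containing $y_1>\dots>y_q>0$, with $\alpha_1=y_1-y_2$ and $\alpha_2=y_2-y_3$. Assume that:*

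- *either $q\ge4$, or $q=3$ and $2,3\in S$;*
- *node $0$ is adjacent only to node $1$, and $\{0,1,2\}$ is of type $A_3$.*

*Scale $\alpha_0$ so that $\alpha_0+\alpha_1$ is a root, and put $y_0=\alpha_0+y_1$. Then $P$ is an arrangement $D_{q+1}^{S'}$ in the coordinates $y_0,\dots,y_q$.*

*Proof.* Consider a chamber of the $\{1,\dots,q\}$-residue, with three largest signed coordinates $y>y'>y''$. Call it *regular* if:

- $y_0-y$ is a simple root whose only neighbour is $y-y'$;
- the flat spanned by $y_0-y$, $y-y'$, $y'-y''$ consists of the six differences of $y_0,y,y',y''$.

In a regular chamber we call these three nodes $0,1,2$. The chamber $K$ is regular.

Suppose $q\ge4$. Crossing node $1$ or $2$ takes place inside the flat of type $A_3$, and preserves regularity by Lemma 2.1(a). Crossing a node adjacent to none of $0,1,2$ also preserves regularity. Any remaining node of $F$ has a root $y''-y'''$, where $y'''$ is a signed coordinate with a fourth index. Together with $0,1,2$, it spans a flat of type $A_4$ by Lemma 4.3(b). So crossing it preserves regularity too. Thus every signed coordinate occurs as $y$ in a regular chamber.

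Suppose $q=3$, and let $K'$ be regular with $y=y_1$. Its node $3$ has root $y''$. Crossing node $1$ or $2$ preserves regularity as before. In $s_3K'$, the triple $\{0,1,2\}$ is a path with labels $3,3$. In $s_1K'$, node $0$ is adjacent to neither $2$ nor $3$. By Lemma 2.1(a), nodes $0$ and $2$ are therefore non-adjacent in $s_3s_1K'=s_1s_3K'$. Lemma 4.3(a) now shows that $s_3K'$ is regular. Hence all eight chambers with $y=y_1$ are regular. Crossing node $1$ in them gives regular chambers with $y=\pm y_2$ and $y=\pm y_3$.

In either case, cross node $0$ of a regular chamber. The new simple roots are $y-y_0$, $y_0-y'$, and roots involving neither $y$ nor $y_0$. So the closure of the new chamber contains the vector $e_y$ with $y=1$ and all other coordinates zero.

A root outside $F$ can be written as $\beta=y_0+\sum_{j\ge1}a_jy_j$. It is positive throughout the residue, because it is positive on the common ray $y_0>0$, $y_1=\dots=y_q=0$. So $\beta(e_y)\ge0$ unless $\beta=y_0-y$.

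If $q\geq4$, it follows that the roots outside $F$ are the $y_0\pm y_j$ and possibly $y_0$, as required.

If $q=3$, they are $y_0\pm y_2$, $y_0\pm y_3$, and some roots in $\langle y_0,y_1\rangle$, including $y_0-y_1$. The plane spanned by the differences of $y_0,-y_1,y_2,y_3$ contains the five roots $y_0-y_2$, $y_0-y_3$, $y_2-y_3$, $y_1+y_2$, $y_1+y_3$. It is irreducible, so it has a sixth point, which can only be $y_0+y_1$. Lemma 4.1(a), applied in $\langle y_0,y_1,y_2\rangle$, finishes the proof. ∎

**Proposition 4.5.** *Let $r\ge6$, and let the diagram of $K$ be a path. Suppose that every connected triple is of type $A_3$, except that each end triple may instead be classical with label $4$ on the end edge. Then $P$ is classical.*

*Proof.* If there is no exceptional end, apply Lemma 4.3. An exceptional end triple has labels $4,3$, so it is a $D_3^S$ with $2,3\in S$, as in Lemma 4.4. If there is exactly one exceptional end, apply that lemma repeatedly along the path.

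We show that two exceptional ends are impossible. Put $p=r-1\ge5$, and apply Lemma 4.4 repeatedly from each end. We obtain coordinates in which the simple roots are
$$x_1,\quad x_2-x_1,\quad\dots,\quad x_p-x_{p-1},\quad z-x_p,$$
and in which $F_{\{1,\dots,r-1\}}$ and $F_{\{2,\dots,r\}}$ are of the form $D_p^S$ in the coordinates $x_i$ and $z-x_i$, respectively.

Work in the affine chart $z=1$. Call a pair $u,v\in\mathbb Z^p$ with $v-u\in\{\pm1\}^p$ *good* if:

- the hyperplanes through $u$, and those through $v$, form translates of arrangements $D_p^S$, possibly for different sets $S$;
- some chamber has $u$ and $v$ as vertices, and the walls opposite to them are non-adjacent nodes.

The pair $0,(1,\dots,1)$ is good. We claim that a good pair $(u,v)$ remains good if $u$ is fixed and one coordinate of $v-u$ changes sign. By symmetry, assume that $u=0$ and $v=(1,\dots,1)$, and let $v'=(-1,1,\dots,1)$.

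The chambers with vertices $u,v$ correspond to the orderings of the coordinates. The chamber $K_1$ for $x_1<\dots<x_p$ has simple roots
$$\lambda,\quad x_2-x_1,\quad\dots,\quad x_p-x_{p-1},\quad\rho,$$
where $\lambda\in\{x_1,\ x_1+x_2\}$ and $\rho\in\{1-x_p,\ 2-x_{p-1}-x_p\}$. Since $p\ge5$, the nodes $\lambda,\rho$ have no common neighbour. The same holds for every ordering. By Lemma 2.1(a) and goodness, $\lambda$ and $\rho$ are non-adjacent in $K_1$.

If $\lambda=x_1+x_2$, put $K_2=K_1$. Otherwise, obtain $K_2$ by crossing $\lambda$. The simple roots of $K_2$ are
$$\mu,\quad x_1+x_2,\quad x_3-x_2,\quad\dots,\quad x_p-x_{p-1},\quad\rho,$$
where $\mu=x_2-x_1$ or $\mu=-x_1$. Neither of the first two nodes is adjacent to $\rho$. The vertices opposite to $\rho$ and $\mu$ are $u$ and $v'$.

Apply Lemma 4.4 to the flat of hyperplanes through $v'$, with $q=p-1$, $y_0=1+x_1$ and $y_j=1-x_{j+1}$. The flat $F$ of that lemma is known from the hyperplanes through $v$. The required triple of type $A_3$ is known from those through $u$. So $(u,v')$ is good, which proves the claim.

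Changing all the signs shows that $(u,2u-v)$ is good. Goodness is symmetric, so by iteration all the points $u+k(u-v)$, $k\ge0$, are vertices. This is impossible in a finite arrangement. ∎

## 5. Proof of Theorem B

Let $P$ be irreducible and simplicial of rank $r\ge3$. For a chamber $K$, put
$$w_{ij}=3-\frac6{m_{ij}},\qquad W(K)=\sum_{i<j}w_{ij}.$$
The weight $w_{ij}$ is $0$ on non-edges, $1$ on edges labelled $3$, and at least $3/2$ on all other edges. Write $\mathbb E$ for the average over chambers, and define
$$b(P)=\mathbb E\,W(K)-(r-1).$$
Since all diagrams are connected, $b(P)\ge0$.

In rank three, each of the $N/4+1$ projective vertices contributes $4$ to $\sum_K\sum_{i<j}1/m_{ij}$. Therefore
$$\mathbb E\,W=3-\frac{24}N,\qquad b(P)=1-\frac{24}N<1.\tag{6}$$

For an irreducible plane $F$ with $n$ points and $N$ chambers, put
$$d(F)=3-\frac{24(n-3)}N.$$
In the three cases of Lemma 2.3 we have $d=0$, $d=1/5$ and $d\ge1/3$, respectively.

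For an edge $ij$ of the diagram of $K$, let $t_{ij}\ge1$ be the number of connected triples containing it. Put
$$\Phi(K)=\sum_{\text{nodes }i}\binom{\deg i-1}2+2\sum_{\text{edges }ij}(t_{ij}-1)(w_{ij}-1).$$
Either $\Phi(K)=0$ or $\Phi(K)\ge1$. For $r\ge4$, we have $\Phi(K)=0$ exactly when the diagram is a cycle with all labels $3$, or a path with all labels $3$ except possibly on its end edges.

### The restriction formula

**Proposition 5.1.** *For $r\ge4$,*
$$\mathbb E\,\frac1r\sum_{i=1}^rb(P/\alpha_i)=b(P)+\frac1r\,\mathbb E\Big(\Phi(K)+\sum_Td(F_T)\Big),\tag{7}$$
*where $T$ runs over the connected triples of $K$. Consequently $0\le b(P)<1$ in every rank $r\geq3$.*

*Proof.* For any triple $T$, let $W(T)$ be the sum of its three weights, and put
$$W'(T)=\sum_{i\in T}\Big(3-\frac6{|F_T/\alpha_i|}\Big).$$
Summing over all triples gives
$$\sum_TW(T)=(r-2)W(K),\qquad\sum_TW'(T)=\sum_iW(K/i).$$
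If $T$ is disconnected, then $W'(T)=W(T)$.

Let $F$ be an irreducible plane with $n$ points and $N$ chambers. Each $e\in F$ is a wall of $4|F/e|$ chambers of $F$. So the average of $W'$ over the chambers of $F$ is $9-24n/N$. By (6), this equals the average of $3W-3+d(F)$.

By (F3), the pairs $(K,T)$ with $F_T=F$ represent all chambers of $F$ equally often. Hence
$$\mathbb E\sum_iW(K/i)=\mathbb E\Big((r-2)W(K)+\sum_{T\text{ connected}}\big(2W(T)-3+d(F_T)\big)\Big).\tag{8}$$

Next we check that
$$\sum_{T\text{ connected}}(2W(T)-3)=2W(K)-r+\Phi(K).\tag{9}$$
If all edges have weight $1$, both sides equal $\sum_i\binom{\deg i}2$. Increasing the weight of an edge $ij$ by $\delta$ increases both sides by $2t_{ij}\delta$. This proves (9).

Each chamber of each restriction $P/e$ is a facet of exactly two chambers of $P$. So the left side of (7) equals $\frac1r\mathbb E\sum_iW(K/i)-(r-2)$. Now (8) and (9) give (7).

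Since $\Phi$ and $d$ are nonnegative, some restriction satisfies $b(P/e)\ge b(P)$. Induction from (6) gives $b(P)<1$. ∎

### The gain in the non-classical case

**Proposition 5.2.** *If $r\ge6$ and $P$ is not classical, then*
$$\mathbb E\Big(\Phi(K)+\sum_Td(F_T)\Big)\ge\frac13.$$

*Proof.* For a connected triple $T$, put
$$\epsilon(T)=\begin{cases}0&\text{if $T$ is classical,}\\ 1/3&\text{if $T$ is non-classical and its diagram is a path,}\\ -1/3&\text{if $T$ is non-classical and its diagram is a triangle.}\end{cases}$$
By Lemma 2.3, the average of $\epsilon$ over the chambers of an irreducible plane $F$ is at most $d(F)$. In case (b) of that lemma, the average is at most $(48-12)/180=1/5$. So it suffices to prove that $\mathbb E\,\Psi\ge1/3$, where
$$\Psi(K)=\Phi(K)+\sum_T\epsilon(T).$$

Call $K$ *neutral* if $\Phi(K)=0$ and all its connected triples are classical. Neutral chambers have $\Psi=0$.

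**Step 1: every other chamber has $\Psi\ge1/3$.** This is clear if the diagram has no triangles. Suppose that it has $\Delta\ge1$ triangles, and put $\Phi_0=\sum_i\binom{\deg i-1}2$. Every triangle contains a node of degree at least three. Hence
$$\Delta\le\sum_{\deg i\ge3}\binom{\deg i}2\le3\Phi_0.$$
The first inequality is strict. Otherwise, the neighbours of any node of degree at least three would be pairwise adjacent. They would then have degree at least three themselves, and each triangle would be counted three times. So $\Delta\le3\Phi_0-1$, and $\Psi\ge\Phi_0-\Delta/3\ge1/3$.

**Step 2: every neutral chamber has a triple with labels $3,3$ that is not of type $A_3$.** Suppose that a neutral chamber has no such triple. If its diagram is a path, then Proposition 4.5 applies, because labels in classical triples are at most $4$. So $P$ is classical, contrary to assumption.

Otherwise the diagram is a cycle whose connected triples are all of type $A_3$. By Lemma 4.3, any four consecutive nodes span a flat of type $A_4$. Cross any node. By Lemma 2.1(a) and the type of the triple centred at that node, the new diagram is again a cycle. Each of its connected triples is unchanged or lies in one of these flats, so it is again of type $A_3$. Thus every chamber has a cycle with all labels $3$ as its diagram. This gives $b(P)=1$, contradicting Proposition 5.1.

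**Step 3: redistribution.** For each neutral chamber $K$, choose a triple as in Step 2, and let $K'$ be obtained by crossing its middle node. By Lemmas 4.3(a) and 2.1(a), the underlying graph of $K'$ is that of $K$ with one additional edge, which turns this triple into a triangle.

This is the only triangle of $K'$, and it is classical. Since $K'$ has a node of degree three, $\Psi(K')\ge1$. We recover $K$ from $K'$ by crossing a node of degree two in this triangle. There are at most two such nodes, so at most two neutral chambers give the same $K'$.

For each neutral $K$, transfer $1/3$ from $K'$ to $K$. Every chamber now has value at least $1/3$, and the total is unchanged. ∎

**Proof of Theorem B.** Let $P$ be a non-classical irreducible simplicial arrangement of rank $r\ge6$. By Propositions 5.1 and 5.2, some restriction satisfies
$$b(P/e)\ge b(P)+\frac1{3r}.$$
It is irreducible by Lemma 2.1(c), and non-classical by Proposition 4.2. Iterating, we reach an irreducible simplicial arrangement $P'$ of rank five with
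$$1>b(P')\ge\frac13\sum_{k=6}^r\frac1k.$$
Since $\sum_{k=6}^{111}1/k=3.0079\ldots$, we conclude that $r\le110$. ∎

**Proof of the Main Theorem.** By Theorems A and B, a non-classical irreducible simplicial arrangement of rank at least four has rank at most $110$ and at most $\max(n_4,\dots,n_{110})$ hyperplanes. There are only finitely many combinatorial types of such arrangements. ∎
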